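\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[paper=a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\bC}{\mathbf C}
\newcommand{\bL}{\mathbf L}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\TV}{\mathrm{TV}}
\renewcommand{\d}{\,\mathrm{d}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Strong Feller property for Bessel SPDEs]{The strong Feller property for Bessel SPDEs persists below dimension three}
\author{Claude}
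\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is $\delta_0<3$ such that, for $\delta\in(\delta_0,3)$ and arbitrary Dirichlet boundary values, the Bessel SPDE of dimension $\delta$ is strong Feller on the whole cone of nonnegative functions. Its transition probabilities are H\"older continuous in total variation for the $L^1$ distance, with an exponent which tends to $1$ as $\delta\uparrow3$. This answers a question of Elad Altman and Zambotti for these dimensions, in which the drift is attractive, critical for the scaling, and has to be renormalised. We deduce absolute continuity, exponential ergodicity and convergence of regularised equations from every initial condition. The threshold $\delta_0$ is not explicit, and the dimensions $1$ and $2$ are not covered.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bessel SPDEs}

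Let $\xi$ be a space-time white noise and let $a,a'\geq0$. For $\delta>3$, the Bessel SPDE of dimension $\delta$ is
\begin{equation}\label{spde}
\partial_tu=\frac12\partial_r^2u+\frac{\kappa(\delta)}{2u^3}+\xi,\qquad u(t,0)=a,\quad u(t,1)=a',
\end{equation}
where $\kappa(\delta):=(\delta-1)(\delta-3)/4$. It was solved by Zambotti \cite{Z03}, and it is reversible for the law $P^\delta_{a,a'}$ of the $\delta$-dimensional Bessel bridge from $a$ to $a'$. For $\delta=3$ the singular term becomes a reflection at $0$, and one obtains the Nualart--Pardoux equation \cite{NP,Z01}. In both cases the drift is non-increasing in $u$, so two solutions driven by the same noise can only get closer. This gives well-posedness from every initial condition. Combined with a change of measure, it also gives the \emph{strong Feller property}: the law of $u_t$ depends continuously on $u_0$, even when tested against bounded Borel functions \cite{Z17,Zhang}.

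The dimensions $\delta<3$ are motivated by the dynamics of wetting models. Elad Altman and Zambotti \cite{EAZ} for $a=a'=0$, and Elad Altman \cite{EA} for general boundary values, proved integration by parts formulae for $P^\delta_{a,a'}$. For $1<\delta<3$ these formulae led them to the equation
\begin{equation}\label{renorm}
\partial_tu=\frac12\partial_r^2u+\frac{\kappa(\delta)}2\,\partial_t\int_0^\infty\big(\ell^z_{t,r}-\ell^0_{t,r}\big)z^{\delta-4}\d z+\xi,
\end{equation}
where $\ell^z_{t,r}\,z^{\delta-1}\d z$ is the occupation measure of $u(\cdot,r)$ up to time $t$. Using Dirichlet forms, they constructed weak versions of the dynamics for $\delta=1$ \cite{EAZ} and $\delta=2$ \cite{EA}.

\subsection{The strong Feller problem for $\delta<3$}

A Dirichlet form only defines a process outside an exceptional set of initial conditions, and says nothing about a given one, such as $u_0=0$. Whether Bessel SPDEs are strong Feller for $\delta<3$ is posed as an open problem in \cite{EAZ}, where the analogous result for one-dimensional Bessel processes \cite{EA18} is given as evidence. In \cite{DEO} the same problem is identified as one of the obstacles to proving scaling limits by the method of \cite{Z04}. For recent work on related equations we refer to \cite{GR,LLZ}. To our knowledge, the property has not been established for any $\delta<3$.

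For $2<\delta<3$, the drift away from $0$ is $-c(\delta)u^{-3}$, where
\[
c(\delta):=-\frac{\kappa(\delta)}2\in\Big(0,\frac18\Big).
\]
There are three difficulties. First, this drift is increasing in $u$, so it drives solutions apart, and $u(t,r)^{-3}$ has infinite mean at equilibrium. Second, the equation is invariant under $u\mapsto\lambda^{-1}u(\lambda^4t,\lambda^2r)$, so the drift does not become weaker at small scales. In contrast, the strong Feller theorem of \cite{HM} and the results of \cite{ABLM,BM} on distributional drifts concern subcritical equations. Third, the initial condition may vanish on a complicated closed set. It then sees the singularity at once and at all scales, and it need not resemble a sample of the invariant measure.

\subsection{Our results}

We solve the problem for an interval of dimensions below $3$. Let $\cH:=\partial_t-\frac12\partial_r^2$, and let $Z$ solve $\cH Z=\xi$ with zero initial and boundary values. Set
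\[
K:=\{x\in C([0,1]):\ x\geq0,\ x(0)=a,\ x(1)=a'\}.
\]
We write $\|\cdot\|_1$ for the $L^1$ norm and $\|\nu\|_\TV:=\sup_{|f|\leq1}|\nu(f)|$.

\subsubsection{The strong Feller property}

The counterterm in \eqref{renorm} involves only the local time at level $0$. Whatever precise meaning is given to that equation, its solutions should therefore have the following property.

\begin{df}
A \emph{local solution} is a continuous adapted $K$-valued process $u$ such that, almost surely, $\cH(u-Z)=-c(\delta)u^{-3}$ in the sense of distributions on the open set $\{(t,r)\in(0,\infty)\times(0,1):u(t,r)>0\}$.
\end{df}

This definition does not prescribe the behaviour at $0$. Part (i) of our main theorem shows that the invariant measure does.

\begin{thm}\label{main}
Let $\gamma\in[1/2,1)$. There exist $\delta_\gamma\in(2,3)$ and $C<\infty$ such that the following holds for all $\delta\in(\delta_\gamma,3)$ and $a,a'\geq0$.
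\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For every $x\in K$ there is a local solution $u^x$ started from $x$, adapted to the filtration of $\xi$, which lies above every local solution started from $x$. These solutions form a Markov process whose semigroup $(Q_t)$ is symmetric with respect to $P^\delta_{a,a'}$. Any local solution $u$ which has law $P^\delta_{a,a'}$ at all times coincides almost surely with $u^{u_0}$.
\item For all $x,y\in K$, with $m:=\|x-y\|_1$,
\begin{align}
\|Q_t(x,\cdot)-Q_t(y,\cdot)\|_\TV&\leq C\,t^{-\frac{2+\gamma}4}\,(m^\gamma+m),&&t>0,\label{tv}\\
\E\|u^x_t-u^y_t\|_1&\leq C\,(m^\gamma+m),&&t\leq1.\label{mean}
\end{align}
\item For all $x\in K$ and $t>0$, the measure $Q_t(x,\cdot)$ is absolutely continuous with respect to $P^\delta_{a,a'}$. There are $C',\lambda>0$, independent of $x$ and $t$, such that
\[
\|Q_t(x,\cdot)-P^\delta_{a,a'}\|_\TV\leq C'(1+\|x\|_1)e^{-\lambda t}.
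\]
\end{enumerate}
\end{thm}

By \eqref{tv}, the kernel $Q_t(x,\cdot)$ extends by continuity to all nonnegative $x\in L^1(0,1)$. In particular the semigroup is strong Feller on the cone of $L^2(0,1)$ used in \cite{EAZ,EA}. In Section \ref{sec_form} we check that its Dirichlet form extends the gradient form of $P^\delta_{a,a'}$, and that its drift is the one in \eqref{renorm} in a weak sense.

\subsubsection{Estimates which are uniform in the regularisation}

For $c>0$, let $\cB_c$ be the set of bounded Lipschitz functions $b:\R_+\to\R$ such that
\[
-c\,u^{-3}\leq b(u)\leq0,\qquad u>0.
\]
For $b\in\cB_c$ we consider the reflected equation, with the same boundary values,
\begin{equation}\label{reg}
\cH v=b(v)+\eta+\xi,\qquad v\geq0,\quad\eta\geq0,\quad\int v\d\eta=0.
\end{equation}

\begin{thm}\label{unif}
Let $\gamma\in[1/2,1)$. There exists $c_\gamma\in(0,1/8)$ such that \eqref{tv} and \eqref{mean} hold for equation \eqref{reg}, for every $b\in\cB_{c_\gamma}$, with a constant depending only on $\gamma$.

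In Theorem \ref{main} one may define $\delta_\gamma$ by $c(\delta_\gamma)=c_\gamma$. Let $\delta\in(\delta_\gamma,3)$, and let $b_n\in\cB_{c_\gamma}$ converge to $-c(\delta)u^{-3}$ locally uniformly on $(0,\infty)$. Then, for all $x\in K$ and $t>0$, the corresponding solutions satisfy $\|v^{n,x}_t-u^x_t\|_1\to0$ in probability.
\end{thm}

Note that no bound on $b'$ enters these estimates.

\subsubsection{The method}

We never linearise the equation. Call \emph{perturbation of scale $\sigma$} a change of the initial condition which has width $\sigma^2$ and mass $\sigma^3$. For the Nualart--Pardoux equation, it changes the law at time $1$ by $O(\sigma^3)$. A change of height $\sigma$ on the whole interval consists of $\sigma^{-2}$ such perturbations, so any exponent larger than $2$ would be enough for continuity. We use the gap between $2$ and $3$ to absorb the effect of the drift.

The proof has two halves. In Section \ref{sec_holder} we assume that the solution stays close to the Nualart--Pardoux solution at every scale up to a time horizon $T$, and we deduce the exponent $2+\gamma$ up to that horizon. In Section \ref{sec_close} we show that this H\"older estimate improves the closeness when $c$ is small, because it transfers information from equilibrium to arbitrary initial conditions. The two halves are combined by induction on $T$.

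Several ingredients are classical. The summation of local influences comes from the criteria of Dobrushin and Shlosman \cite{DS}. Couplings by change of measure were developed in \cite{ATW} and applied to reflected SPDEs in \cite{Zhang}. Inexact versions are used for irregular coefficients in \cite{KS,BM}. The improvement by compactness is in the spirit of \cite{AL}. The passage from convergence of invariant measures to convergence of equicontinuous semigroups is the principle of \cite{Z04,ASZ}. Lemma \ref{JN} is a John--Nirenberg argument, as in \cite{Le}.

Section \ref{sec_prelim} collects facts on reflected equations and Bessel bridges. After the two sections just described, Section \ref{sec_limit} removes the regularisation and proves both theorems. A lemma on invariant measures is proved in the Appendix.

\section{Reflected heat equations and Bessel bridges}\label{sec_prelim}

In order to use scaling, we work on an arbitrary \emph{domain}, that is, a compact interval $I$ together with two nonnegative boundary values. The set $K$, the process $Z$ and the Bessel bridge law $P^\delta$ are defined accordingly. We denote by $G_t$ the Dirichlet heat semigroup on $I$. We denote by $h^x$ the solution of $\cH h=0$ with initial condition $x$ and the given boundary values. We fix $\gamma\in[1/2,1)$. Constants $C$ may depend on $\gamma$, but not on the domain, the initial condition or the drift.

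\subsection{Comparison, change of measure and scaling}

Let $b\leq0$ be bounded and Lipschitz with constant $L$. Consider any filtered probability space carrying the white noise $\xi$, and a bounded predictable field $\phi$. We denote by $v^{x,\phi}$ the solution of \eqref{reg} started from $x\in K$, with $\xi$ replaced by $\xi+\phi$. It exists, is unique and continuous, and is a deterministic adapted function of $x$ and $\xi+\phi$, see \cite{NP,Otobe,Z17}. We write $v^x:=v^{x,0}$, and $Q^b_t$ for its semigroup. When $b=0$ we write $\bar v$ and $\bar Q_t$.

Let $v$ and $\tilde v$ solve two such equations with the same noise on a common space-time rectangle. The reflection measure of $v$ vanishes on the open set $\{v>\tilde v\}$, so
\[
\cH(v-\tilde v)\leq b(v)-\tilde b(\tilde v)+\phi-\tilde\phi\qquad\text{on }\{v>\tilde v\}.
\]
By the maximum principle, solutions are thus monotone in the drift and in the initial and boundary values. For the same reason,
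\begin{equation}\label{lip}
|v^{y,\phi}_t-v^x_t|\leq e^{Lt}\Big(G_t|x-y|+\int_0^tG_{t-s}|\phi_s|\d s\Big).
\end{equation}

If $\iint\phi^2\leq2$, then $\xi+\phi$ is a white noise under an equivalent probability measure, by Girsanov's theorem. Every moment of the density and of its inverse is bounded by a universal constant. In particular, for $F\geq0$,
\begin{equation}\label{girs}
\E F(\xi+\phi)\leq C\big(\E F(\xi)^2\big)^{1/2}.
\end{equation}

The map $v\mapsto\lambda^{-1}v(\lambda^4t,\lambda^2r)$ sends solutions to solutions on a rescaled domain, with drift $\lambda^3b(\lambda\,\cdot)$. It preserves the classes $\cB_c$.

For $\theta>0$ and $r_0\in\R$ we define
\[
\omega_{\theta,r_0}(t,r):=e^{t/2\theta}\cosh\frac{r-r_0}{\sqrt\theta},\qquad
[f]_{\theta,r_0}:=\theta^{-1/4}\sup_{t\leq\theta,\,r\in I}\frac{|f(t,r)|}{\omega_{\theta,r_0}(t,r)}.
\]
Note that $\cH\omega_{\theta,r_0}=0$. We have $\E|Z(t,r)-Z(t',r')|^2\leq C(|r-r'|+|t-t'|^{1/2})$ uniformly in $I$. Kolmogorov's criterion therefore gives $\E[Z]^p_{\theta,r_0}\leq C_p$ for all $p\geq1$. By comparison,
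\[
h^x+Z\leq\bar v^x\leq h^x+Z+\theta^{1/4}[Z]_{\theta,r_0}\,\omega_{\theta,r_0}
\]
up to time $\theta$, whence
\begin{equation}\label{barv}
\E[\bar v^x-h^x]^p_{\theta,r_0}\leq C_p.
\end{equation}
Finally, let $s\leq\theta$, and let $f$ be a random field with $\E[f]^p_{s,r}\leq A^p$ for all $r\in\R$. Covering $\R$ by intervals of length $\sqrt s$ and summing, we obtain
\begin{equation}\label{cover}
\E\sup_{t\leq s,\,r\in I}\Big(\frac{|f(t,r)|}{\omega_{\theta,r_0}(t,r)}\Big)^p\leq C_p\,A^p\,s^{p/4}\sqrt{\theta/s}.
\end{equation}

\subsection{A coupling}

\begin{lm}\label{steer}
Let $x,y\in K$ and $t>0$. There is a predictable field $\psi$, vanishing outside the time interval $[t/2,t]$, such that $|\psi_s|\leq2t^{-1}e^{Lt}G_s|x-y|$ and $v^{y,\psi}_t=v^x_t$. Consequently,
\begin{equation}\label{apriori}
\|Q^b_t(x,\cdot)-Q^b_t(y,\cdot)\|_\TV\leq Ce^{Lt}t^{-3/4}\|x-y\|_1.
\end{equation}
\end{lm}

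\begin{proof}
Let $Y$ solve \eqref{reg} from $y$, with the additional drift $\psi_s:=-(Y_s-v^x_s)/(t-s)$ for $s\in[t/2,t)$. The maximum principle gives
\[
|Y_s-v^x_s|\leq\frac{2(t-s)}t\,e^{Ls}G_s|x-y|,\qquad t/2\leq s<t.
\]
This proves the first claim. Since $\|G_sf\|_{L^2}\leq Cs^{-1/4}\|f\|_1$, we have $\iint\psi^2\leq Ce^{2Lt}t^{-3/2}\|x-y\|_1^2$. Girsanov's theorem and Pinsker's inequality yield \eqref{apriori}.
\end{proof}

\subsection{Invariant measures}

Let $b\in\cB_c$ and $B(u):=-\int_u^\infty b$. The semigroup $Q^b_t$ is symmetric with respect to the probability measure
\[
\mu^b(\mathrm dX)\ \propto\ \exp\Big(2\int_IB(X_r)\d r\Big)P^3(\mathrm dX).
\]
Moreover, for $F\in C^1(L^2(I))$ with bounded gradient, the stationary solution satisfies
\begin{equation}\label{energy}
\frac1t\,\E\big(F(v_t)-F(v_0)\big)^2\leq\int\|\nabla F\|^2_{L^2}\d\mu^b.
\end{equation}
Both facts follow by penalisation from the corresponding ones for equations without reflection, see \cite{Z01,Z02,Otobe,Z17}. Recall also that, for $\delta\geq2$, the measure $P^\delta$ charges every nonempty open subset of $K$. The proof of the next result is postponed to Appendix \ref{app}.

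\begin{lm}\label{static}
Let $c_0<1/8$ and $\delta\in(2,3]$. Assume that $b_n\in\cB_{c_0}$ converges to $\kappa(\delta)/(2u^3)$ locally uniformly on $(0,\infty)$. Then, on every domain, $\mu^{b_n}\to P^\delta$ weakly for the $L^2$ topology.
\end{lm}

We use it through the following observation.

\begin{lm}\label{ascoli}
In the setting of Lemma \ref{static}, let $F_n:K\to\R$ be uniformly bounded and equicontinuous for $\|\cdot\|_1$. Assume that $\liminf F_n\geq0$ pointwise and that $\int F_n\d\mu^{b_n}\to0$. Then $F_n\to0$ uniformly on compact sets.
\end{lm}

\begin{proof}
Every subsequence has a further subsequence which converges, uniformly on compact sets, to a continuous function $F\geq0$. Along it, $\int F_n\d\mu^{b_n}\to\int F\d P^\delta$ by equicontinuity. Since $P^\delta$ has full support, $F=0$.
\end{proof}

\section{H\"older continuity of the semigroup}\label{sec_holder}

\subsection{The statement}

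We measure the effect of the drift by the \emph{discrepancy}
\[
D^x:=\bar v^x-v^x\geq0.
\]

\begin{df}
The drift $b$ has property $\bC(T,\Lambda)$ if $\PP([D^x]_{\theta,r_0}>\Lambda)\leq1/2$ for every domain and all $x\in K$, $r_0\in\R$ and $\theta\leq T$.
\end{df}

For a stopping time $\tau$, let $D^{(\tau)}$ be the discrepancy obtained by restarting both equations from $v^x_\tau$ at time $\tau$. Given $\cF_\tau$, it has the law of $D^y$ with $y=v^x_\tau$. Applying \eqref{lip} with $b=0$ we get
\begin{equation}\label{restart}
D^x_{\tau+t}\leq G_tD^x_\tau+D^{(\tau)}_t.
\end{equation}

\begin{lm}\label{JN}
Property $\bC(T,\Lambda)$ implies that $\E[D^x]^p_{\theta,r_0}\leq C_p\Lambda^p$ for all $\theta\leq T$ and $p\geq1$. It also implies $\bC(2T,C_*\Lambda)$, where $C_*\geq1$ is a universal constant.
\end{lm}

\begin{proof}
Write $\omega=\omega_{\theta,r_0}$. Let $\tau$ be the infimum of the times $t$ at which $\sup_rD^x_t/\omega_t>n\Lambda\theta^{1/4}$. We have $G_t\omega_\tau\leq\omega_{\tau+t}$ and $\omega_t\leq\omega_{\tau+t}$. Hence \eqref{restart} gives $[D^x]_{\theta,r_0}\leq n\Lambda+[D^{(\tau)}]_{\theta,r_0}$ on $\{\tau<\theta\}$. By induction, $\PP([D^x]_{\theta,r_0}>n\Lambda)\leq2^{-n}$, which proves the first claim.

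For $\theta\leq2T$, apply \eqref{restart} at time $\theta/2$, and apply \eqref{cover} with $s=\theta/2$ to $D^x$ and to $D^{(\theta/2)}$. This gives $\E[D^x]_{\theta,r_0}\leq C\Lambda$, and Markov's inequality concludes.
\end{proof}

The goal of this section is the following result.

\begin{prop}\label{holder}
There exists $\Lambda_1\in(0,1]$, depending only on $\gamma$, with the following property. Assume that $b$ satisfies $\bC(T,\Lambda_1)$ for some $T\geq1$. Then, on every domain of length at most $1$, equation \eqref{reg} satisfies \eqref{tv} for $t\leq T$ and \eqref{mean} for $t\leq1$, with a constant depending only on $\gamma$.
\end{prop}

We call $(x,y)\in K^2$ a \emph{$(\sigma,r)$-pair} if $x=y$ outside $[r-\sigma^2,r+\sigma^2]$ and $\|x-y\|_1\leq\sigma^3$. For $g:K\to\R$, let $\osc(g;\sigma,r)$ be the supremum of $|g(x)-g(y)|$ over all such pairs. Let $\cG(\theta,r_0)$ be the set of Borel functions $g$ such that
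\[
\osc(g;\sigma,r)\leq\sigma^{2+\gamma}\exp\Big(\frac{|r-r_0|}{4\sqrt\theta}\Big),\qquad0<\sigma\leq\theta^{1/4},\quad r\in\R.
\]
We also need to know that perturbations remain localised in space. A predictable field $\phi$ is \emph{$(\theta,r_0)$-admissible} if $|\phi(t,r)|\leq\theta^{-3/4}e^{-2|r-r_0|/\sqrt\theta}$.

\begin{df}
The drift $b$ has property $\bL(T,N)$ if
\[
\E\int_Ie^{|r-r_0|/\sqrt\theta}\,|v^{y,\phi}_t-v^x_t|\d r\leq N\theta^{3/4}
\]
for every domain, all $t\leq\theta\leq T$ and $r_0\in\R$, every $(\theta^{1/4},r_0)$-pair $(x,y)$, and every $(\theta,r_0)$-admissible $\phi$ on any filtered probability space.
\end{df}

Both properties are compatible with scaling. By \eqref{lip}, there is a universal $N_*\geq1$ such that $\bL(T,N_*)$ holds whenever $LT\leq1$. In the rest of this section we write $Q_t$ for $Q^b_t$.

\subsection{Estimates at a single scale}

\begin{lm}\label{decomp}
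Let $g\in\cG(1,0)$ and $x,y\in K$, and set $m_i:=\int_{I\cap[i-1,i+1]}|x-y|$. Then
\[
|g(x)-g(y)|\leq C\sum_{i\in\mathbb Z}e^{|i|/4}\,(m_i^\gamma+m_i).
\]
\end{lm}

\begin{proof}
Let $(\chi_i)$ be the partition of unity by tent functions supported in $[i-1,i+1]$. We go from $x$ to $y$ by adding the functions $\chi_i(y-x)$ one at a time. Fix $i$ with $m_i>0$, and let $\sigma:=m_i\wedge1$. Using tents of half-width $\sigma^2$, split $\chi_i(y-x)$ into at most $C\sigma^{-2}$ pieces. Then divide each piece into as few equal parts of $L^1$ norm at most $\sigma^3$ as possible. This produces at most $C\sigma^{-2}+m_i\sigma^{-3}$ increments.

All intermediate functions are pointwise convex combinations of $x$ and $y$, so they belong to $K$. Each increment changes $g$ by at most $Ce^{|i|/4}\sigma^{2+\gamma}$, and the claim follows.
\end{proof}

In the next two lemmas we assume $\bC(1,\Lambda)$ and $\bL(1,N)$, with $N\geq1$ and $\Lambda N^3\leq1$. We take $g\in\cG(1,0)$ and $t\leq1$.

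\begin{lm}\label{onestep}
Let $(x,y)$ be a $(1,0)$-pair and let $\phi$ be $(1,0)$-admissible. Then
\[
\E|g(v^{y,\phi}_t)-g(v^x_t)|\leq C.
\]
If moreover $\bar v^{y,\phi}_t=\bar v^x_t$ almost surely, then the left-hand side is at most $C(\Lambda N^3)^{1/8}$.
\end{lm}

\begin{proof}
Set $w:=v^{y,\phi}_t-v^x_t$ and $\bar w:=\bar v^{y,\phi}_t-\bar v^x_t$. Let $\bar m_i$ and $n_i$ be the integrals over $I\cap[i-1,i+1]$ of $|\bar w|$ and $|w-\bar w|$ respectively. By \eqref{lip}, $\bar m_i\leq Ce^{-|i|}$. Together with $\bL(1,N)$, this gives $\E n_i\leq CNe^{-|i|}$.

On the other hand, $w-\bar w$ is the difference of two discrepancies, one of which is driven by $\xi+\phi$. Lemma \ref{JN} and \eqref{girs} give $\E n_i\leq C\Lambda$. Since $\gamma\geq1/2$ and $\Lambda\leq1$, Jensen's inequality yields
\[
\E(n_i^\gamma+n_i)\leq C\min(\Lambda,Ne^{-|i|})^{1/2}\leq C(\Lambda N^3)^{1/8}e^{-3|i|/8}.
\]
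We now apply Lemma \ref{decomp}, with $m_i\leq\bar m_i+n_i$. The terms $n_i$ contribute at most $C(\Lambda N^3)^{1/8}$. The terms $\bar m_i$ contribute at most $C$, and they vanish if $\bar w=0$.
\end{proof}

Although $g$ is only H\"older continuous, its response to a small drift is linear. This is where the noise provides a gain.

\begin{lm}\label{linear}
Let $\lambda\in[0,1]$, and let $\psi$ be predictable with $|\psi(s,r)|\leq\lambda e^{-|r|/2}$. Then, for all $x\in K$,
\[
|\E g(v^{x,\psi}_t)-Q_tg(x)|\leq C\lambda.
\]
\end{lm}

\begin{proof}
By Lemma \ref{decomp}, $g$ grows at most linearly in $\|\cdot\|_1$. The martingale $Q_{t-s}g(v^x_s)$, $s\leq t$, therefore has moments of all orders. We represent it as
\begin{equation}\label{repr}
Q_{t-s}g(v^x_s)=Q_tg(x)+\int_0^s\!\!\int_I\zeta\d\xi,
\end{equation}
where $\zeta=\zeta(\xi)$ is a predictable functional of the noise. For $i\in\mathbb Z$, let
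\[
k_i(r):=e^{-2|r-i|},\qquad A^i_s:=\int_0^s\!\!\int_I|\zeta|\,k_i.
\]
Let $\PP^i$ be the Girsanov measure under which $\xi-k_i\operatorname{sgn}\zeta$ is a white noise. Under $\PP^i$, the process $v^x$ solves the equation with the $(1,i)$-admissible drift $k_i\operatorname{sgn}\zeta$. Moreover, $e^{-|i|/4}g\in\cG(1,i)$. We use \eqref{repr}, and then Lemma \ref{onestep} conditionally on $\cF_s$, to obtain
\[
\E^i[A^i_t-A^i_s\,|\,\cF_s]=\E^i[g(v^x_t)\,|\,\cF_s]-Q_{t-s}g(v^x_s)\leq Ce^{|i|/4},\qquad s\leq t.
\]
Write $(A^i_t)^4$ as $4!$ times an integral over ordered times, and condition successively. This gives $\E^i(A^i_t)^4\leq4!\,(Ce^{|i|/4})^4$. By the Cauchy--Schwarz inequality, $\E(A^i_t)^2\leq Ce^{|i|/2}$.

Now apply \eqref{repr} to the noise $\xi+\psi$ and take expectations:
\[
\E g(v^{x,\psi}_t)-Q_tg(x)=\E\int_0^t\!\!\int_I\zeta(\xi+\psi)\,\psi.
\]
We have $|\psi|\leq C\lambda\sum_ie^{-|i|/2}k_i$. By \eqref{girs}, the absolute value of the right-hand side is at most
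\[
C\lambda\sum_ie^{-|i|/2}\,\E A^i_t(\xi+\psi)\leq C\lambda\sum_ie^{-|i|/4}.\qedhere
\]
\end{proof}

\begin{lm}\label{contraction}
There exist $\sigma_0,\Lambda_*\in(0,1)$, depending only on $\gamma$, with the following property. Assume $\bC(\theta,\Lambda)$ and $\bL(\theta,N)$, with $N\geq1$ and $\Lambda N^3\leq\Lambda_*$. Then, for all $r\in\R$ and $g\in\cG(\theta,r)$,
\begin{align}
\osc(Q_tg;\theta^{1/4},r)&\leq C\,\theta^{(2+\gamma)/4},\qquad t\leq\theta,\label{crude}\\
\osc(Q_\theta g;\sigma_0\theta^{1/4},r)&\leq\tfrac14\,(\sigma_0\theta^{1/4})^{2+\gamma}.\label{gain}
\end{align}
\end{lm}

\begin{proof}
By scaling and translation we may take $\theta=1$ and $r=0$. Then \eqref{crude} follows from Lemma \ref{onestep}.

Let $(x,y)$ be a $(\sigma_0,0)$-pair. Lemma \ref{steer}, applied with $b=0$, provides $\psi$ such that $\bar v^{y,\psi}_1=\bar v^x_1$ and $|\psi(s,r)|\leq C\sigma_0^3e^{-2|r|}$. This field is admissible if $\sigma_0$ is small. By Lemmas \ref{linear} and \ref{onestep},
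\begin{align*}
|Q_1g(y)-Q_1g(x)|&\leq|Q_1g(y)-\E g(v^{y,\psi}_1)|+\E|g(v^{y,\psi}_1)-g(v^x_1)|\\
&\leq C\sigma_0^3+C\Lambda_*^{1/8}.
\end{align*}
Since $2+\gamma<3$, we can choose first $\sigma_0$ and then $\Lambda_*$ so that each term is at most $\frac18\sigma_0^{2+\gamma}$.
\end{proof}

\subsection{Iteration over the scales}

\begin{proof}[Proof of Proposition \ref{holder}]
\emph{Step 1: localisation.} We claim that the assumptions of Lemma \ref{contraction} imply $\bL(16\theta,N_0)$, where $N_0$ depends only on $\gamma$ and not on $N$. By scaling, it suffices to make these assumptions with $\theta=1$, and to check the defining inequality at scale $16$ with $r_0=0$.

Let $f(x):=\int_Ie^{|r|/4}x(r)\d r$ and $g_s:=Q_sf$. For $t\leq16$, set
\[
M(t):=\sup\big\{\sigma^{-2-\gamma}e^{-|r|/4}\osc(g_s;\sigma,r):\ s\leq t,\ \sigma\leq1,\ r\in\R\big\}.
\]
This is finite by \eqref{lip}, and $M(0)\leq e^{1/4}$. For all $\theta\leq1$ and $r\in\R$, the function $g_s$ belongs to $M(s)e^{|r|/4}\cG(\theta,r)$.

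Fix $s\leq t$, $\sigma\leq1$ and $r$, and let $\theta:=(\sigma/\sigma_0)^4\wedge1$. If $\sigma\leq\sigma_0$ and $\theta\leq s$, then \eqref{gain} applied to $g_{s-\theta}$ gives
\[
\osc(g_s;\sigma,r)\leq\tfrac14M(t)\,e^{|r|/4}\sigma^{2+\gamma}.
\]
Otherwise $s-s\wedge\theta=(s-1)_+$. Since $\sigma\leq\theta^{1/4}\leq\sigma/\sigma_0$, the bound \eqref{crude} applied to $g_{(s-1)_+}$ gives
\[
\osc(g_s;\sigma,r)\leq C\sigma_0^{-3}M((t-1)_+)\,e^{|r|/4}\sigma^{2+\gamma}.
\]
Thus $M(t)\leq\max\{\frac14M(t),\,CM((t-1)_+)\}$, and it follows that
\begin{equation}\label{M16}
M(16)\leq C.
\end{equation}

Let now $(x,y)$ be a $(2,0)$-pair, let $\phi$ be $(16,0)$-admissible, and set $\phi_0(r):=\frac18e^{-|r|/2}$. By comparison,
\[
|v^{y,\phi}_t-v^x_t|\leq v^{x\vee y,\phi_0}_t-v^{x\wedge y,-\phi_0}_t.
\]
Lemma \ref{decomp} and \eqref{M16} give $g_t(x\vee y)-g_t(x\wedge y)\leq C$ for $t\leq16$. Next, let $z\in K$, $V:=v^{z,\pm\phi_0}$ and $t_j:=j\wedge t$. Then
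\[
\E f(V_t)-g_t(z)=\sum_{j=0}^{15}\E\big[g_{t-t_{j+1}}(V_{t_{j+1}})-Q_{t_{j+1}-t_j}g_{t-t_{j+1}}(V_{t_j})\big],
\]
and each term is bounded in absolute value by $C$, by Lemma \ref{linear} and \eqref{M16}. This proves the claim.

\emph{Step 2: choice of $\Lambda_1$.} Set $N:=N_0\vee N_*$ and $\Lambda_1:=\Lambda_*N^{-3}$, and assume $\bC(T,\Lambda_1)$. Property $\bL(\theta,N)$ holds for small $\theta$. By Step 1 and induction, $\bL(T,N)$ holds. Hence Lemma \ref{contraction} applies for all $\theta\leq T$.

\emph{Step 3: bounded test functions.} Let $f$ be Borel with $|f|\leq1$, and set
\[
M:=\sup\big\{(t^{1/4}/\sigma)^{2+\gamma}\osc(Q_tf;\sigma,r):\ 0<t\leq T,\ \sigma>0,\ r\in\R\big\}.
\]
This is finite by \eqref{apriori} and the trivial bound $\osc\leq2$. Fix $(t,\sigma,r)$ and let $\theta:=(\sigma/\sigma_0)^4$. If $\theta\geq t/2$, the trivial bound shows that the corresponding term is at most $4\sigma_0^{-3}$. If $\theta<t/2$, then $Q_{t-\theta}f\in M(2/t)^{(2+\gamma)/4}\cG(\theta,r)$, and \eqref{gain} shows that the term is at most $M/2$. Therefore $M\leq4\sigma_0^{-3}$.

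In particular $Q_tf\in Ct^{-(2+\gamma)/4}\cG(1,0)$. After translating $I$ into $[0,1]$, Lemma \ref{decomp} gives \eqref{tv}. Finally, with the notation of Step 1, $\E\|v^x_t-v^y_t\|_1\leq g_t(x\vee y)-g_t(x\wedge y)$. So \eqref{mean} follows from \eqref{M16} and Lemma \ref{decomp}.
\end{proof}

\section{Comparison with the Nualart--Pardoux equation}\label{sec_close}

\subsection{The statement}

\begin{prop}\label{close}
For every $\Lambda>0$ there exists $c\in(0,1/8)$ such that every $b\in\cB_c$ satisfies $\bC(T,\Lambda)$ for all $T>0$.
\end{prop}

This follows from a self-improvement property, which we prove in the next two subsections.

\begin{lm}\label{improve}
For every $\Lambda>0$ there exists $c\in(0,1/8)$ such that, for all $b\in\cB_c$ and $T>0$, property $\bC(T,\Lambda_1)$ implies $\bC(T,\Lambda)$.
\end{lm}

\begin{proof}[Proof of Proposition \ref{close}]
We may assume that $\Lambda\leq\Lambda_1/C_*$. Take $c$ as in Lemma \ref{improve}, and $b\in\cB_c$. Since $D^x_t\leq\|b\|_\infty t$, property $\bC(T,\Lambda)$ holds for some $T>0$, which depends on $b$. By Lemma \ref{JN}, $\bC(T,\Lambda)$ implies $\bC(2T,\Lambda_1)$. By Lemma \ref{improve}, this implies $\bC(2T,\Lambda)$. We conclude by induction.
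\end{proof}

We record a consequence of $\bC(1,\Lambda_1)$. Let $s\leq1/2$ and $r_0\in\R$, and set
\[
\Delta_s:=\max_{0\leq j\leq1/s}\ \sup_{t\leq2s,\,r\in I}\frac{D^{(js)}(t,r)}{\omega_{1,r_0}(t,r)}.
\]
Lemma \ref{JN} and \eqref{cover} give $\E\Delta_s^8\leq Cs^{1/2}$. For $t\leq2s$ we have $D_t\leq\Delta_s\,\omega_{1,r_0}$. For $t\in[2s,1]$, choose $j$ with $s\leq t-js\leq2s$. Then, by \eqref{restart},
\begin{equation}\label{grid}
D_t\leq G_{t-js}D_{js}+\Delta_s\,\omega_{1,r_0}(t,\cdot).
\end{equation}

\subsection{Bounded initial conditions}

\begin{lm}\label{bounded}
Fix $M>0$ and an interval $J$ of length at most $1$, with zero boundary values. Let $c_n\to0$, and let $b_n\in\cB_{c_n}$ satisfy $\bC(1,\Lambda_1)$. Let $y_n\in K$ satisfy $y_n\leq M$. Then the discrepancy $D^n$ associated with $b_n$ and $y_n$ tends to $0$ in probability, uniformly on $[0,1]\times J$.
\end{lm}

\begin{proof}
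Let $f(x):=\arctan\|x\|_1$. For $t\in(0,1]$, set $F_{n,t}:=\bar Q_tf-Q^{b_n}_tf\geq0$. By Proposition \ref{holder}, these functions are equicontinuous. By invariance and Lemma \ref{static},
\[
\int F_{n,t}\d\mu^{b_n}=\int(\bar Q_tf-f)\d\mu^{b_n}\longrightarrow\int(\bar Q_tf-f)\d P^3=0.
\]
Lemma \ref{ascoli} shows that $F_{n,t}\to0$ uniformly on compact sets.

Let $0<s\leq t/2$. By \eqref{barv}, Lemma \ref{JN} and \eqref{cover}, we have $\E\|v^{y_n}_s-G_sy_n\|_{L^2}^2\leq Cs^{1/2}$. Indeed, each point of $J$ has second moment at most $Cs^{1/2}$, as one sees by centring the weight at that point. The same holds for $\bar v^{y_n}_s$. The Markov property and \eqref{tv} then give
\[
|F_{n,t}(y_n)-F_{n,t-s}(G_sy_n)|\leq C_t\,s^{\gamma/4}.
\]
The sequence $(G_sy_n)$ is relatively compact in $K$. Letting $n\to\infty$ and then $s\to0$, we obtain $F_{n,t}(y_n)\to0$. Since $v\leq\bar v$ and $\|\bar v^{y_n}_t\|_1$ is tight, it follows that $\|D^n_t\|_1\to0$ in probability for each $t$.

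Finally, \eqref{grid} with $r_0\in J$ gives
\[
\sup_{[0,1]\times J}D^n\leq s^{-1/2}\max_{j\leq1/s}\|D^n_{js}\|_1+C\Delta_s.
\]
We let $n\to\infty$ and then $s\to0$.
\end{proof}

\subsection{General initial conditions}

After rescaling, the initial condition and the boundary values can be arbitrarily large, so compactness is not directly available. We use the Harnack inequality to show that, on a given region, the solution is bounded until a certain time and is far from $0$ shortly afterwards.

\begin{proof}[Proof of Lemma \ref{improve}]
By scaling and translation, it suffices to prove that $\PP([D]_{1,0}>\Lambda)\leq1/2$ when $b\in\cB_c$ satisfies $\bC(1,\Lambda_1)$. Here the domain and $x$ are arbitrary, and we drop $x$ from the notation. Set
\[
\omega:=\omega_{1,0},\qquad X_t:=\sup_{r\in I}\frac{D(t,r)}{\omega(t,r)},\qquad\alpha:=\frac\Lambda4.
\]
We shall choose constants $\tau,R,\rho,M_0,H,n$ and $c$, in this order, depending only on $\Lambda$ and $\gamma$. We shall discard six events, each of probability at most $1/12$.

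\emph{Step 1: a priori bounds.} Each of the following statements holds with probability at least $11/12$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $\tau\leq1/2$ is small and $t_0$ is a given deterministic time, then $X_t\leq X_{t_0}+\alpha$ for all $t\in[t_0,t_0+\tau]$. This follows from \eqref{restart}, Lemma \ref{JN} and \eqref{cover} with $p=8$.
\item If $R\geq1$ is large, then $D\leq\alpha\omega$ for $t\leq1$ and $|r|\geq R$. Indeed, $\E\sup_{t\leq1,|r-i|\leq1}D\leq C$ for every $i\in\mathbb Z$, so that $\E\sup_{t\leq1,|r|\geq R}D/\omega\leq Ce^{-R}$.
\item If $\rho\leq1$ is small, then $D\leq\alpha$ for $t\leq1$ and $\operatorname{dist}(r,\partial I)\leq\rho$. To see this, let $r_0$ be an endpoint of $I$, and bound $G$ by the Dirichlet semigroup of the half-line. For $|r-r_0|\leq\rho$, inequality \eqref{grid} gives $D(t,r)\leq C\rho s^{-1/2}[D]_{1,r_0}+C\Delta_s$. We choose $s$ small, and then $\rho$.
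\item If $M_0$ is large, then $|v-h|\leq M_0$ and $|\bar v-h|\leq M_0$ for $t\leq1$ and $|r|\leq R+1$. This follows from \eqref{barv} and Lemma \ref{JN}.
\end{enumerate}
Let $U:=\{r\in I:|r|\leq R,\ \operatorname{dist}(r,\partial I)\geq\rho\}$. By (b) and (c), $D\leq\alpha\omega$ outside $U$ and at its endpoints. We may thus assume that $U$ is nonempty. Let $U'$ be its closed $\rho/2$-neighbourhood.

\emph{Step 2: a partition of time.} The function $h$ is deterministic, nonnegative and caloric. By the parabolic Harnack inequality \cite{Moser}, there is $H=H(R,\rho,\tau)$ such that
\[
h(t_1,r_1)\leq H\,h(t_2,r_2)\qquad\text{for }r_1,r_2\in U',\quad\tau\leq t_1\leq t_2-\tau,\quad t_2\leq1.
\]
Let $t_*$ be the first time in $[\tau,1]$ at which $\max_{U'}h\geq H(M_0+1)$, and let $t_*:=1$ if there is none. Set $M:=H(M_0+1)+M_0$. By (d),
\[
v\leq\bar v\leq M\ \text{ on }[\tau,t_*)\times U',\qquad v\geq1\ \text{ on }(t_*+\tau,1]\times U'.
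\]
We use (a) with $t_0=0$ and with $t_0=t_*$. So far we have discarded five events, and $X_t\leq\alpha$ for $t\leq\tau$.

\emph{Step 3: the period $[\tau,t_*]$.} Choose $n$ such that $2Me^{-n\rho^2/128}\leq n^{-2}$ and $2/n\leq\alpha$. If $t_*>\tau$, divide $[\tau,t_*]$ into $n$ equal intervals $[t_k,t_{k+1}]$. Cover $U$ by at most $CR/\rho$ intervals $[r_l-\rho/8,r_l+\rho/8]$ with $r_l\in U$, and let $J_l:=[r_l-\rho/2,r_l+\rho/2]\subset U'$. Let $\chi_l:J_l\to[0,1]$ be continuous, equal to $1$ for $|r-r_l|\leq\rho/4$, and equal to $0$ at the endpoints.

Let $v^{k,l}$ and $\bar v^{k,l}$ be the solutions on $J_l$, with zero boundary values and drifts $b$ and $0$, started at time $t_k$ from $\chi_l\,(v_{t_k}\wedge M)$. We apply Lemma \ref{bounded} conditionally on $\cF_{t_k}$ and take a union bound. If $c$ is small enough, then outside a sixth event of probability at most $1/12$,
\[
\bar v^{k,l}-v^{k,l}\leq n^{-2}\quad\text{on }[t_k,t_{k+1}]\times J_l,\qquad\text{for all }k,l.
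\]
By comparison, $v\geq v^{k,l}$.

Consider now $(\bar v-\bar v^{k,l})_+$ on the rectangle $[t_k,t_{k+1}]\times[r_l-\rho/4,r_l+\rho/4]$. It is subcaloric and bounded by $M$, and at time $t_k$ it equals $D_{t_k}\leq X_{t_k}\omega_{t_k}$. A Brownian motion travels a distance $\rho/8$ before time $1/n$ with probability at most $2e^{-n\rho^2/128}$. Hence $\bar v-\bar v^{k,l}\leq X_{t_k}\omega+n^{-2}$ for $|r-r_l|\leq\rho/8$.

Adding these inequalities, we get $D\leq X_{t_k}\omega+2n^{-2}$ on $[t_k,t_{k+1}]\times U$. Since $\omega\geq1$,
\[
X_t\leq\max\{X_{t_k}+2n^{-2},\,\alpha\},\qquad t\in[t_k,t_{k+1}].
\]
Therefore $X_t\leq2\alpha$ for $t\leq t_*$. By (a), $X_t\leq3\alpha$ for $t\leq(t_*+\tau)\wedge1$.

\emph{Step 4: the period $(t_*+\tau,1]$.} During this period $\bar v\geq v\geq1$ on $U$. Neither solution is reflected there, so $\cH D=-b(v)\leq c$. At the endpoints of $U$ we have $D\leq\alpha\omega$. The maximum principle gives $X_t\leq3\alpha+c$.

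Taking $c\leq\alpha$, we conclude that $[D]_{1,0}\leq\Lambda$ with probability at least $1/2$.
\end{proof}

\section{The dynamics below dimension three}\label{sec_limit}

Let $c_\gamma$ be given by Proposition \ref{close} with $\Lambda=\Lambda_1$. The first assertion of Theorem \ref{unif} then follows from Proposition \ref{holder}. From now on $I=[0,1]$, $\delta\in(2,3)$ and $c:=c(\delta)<c_\gamma$.

\subsection{Removing the regularisation}

Let $v^{\eps,x}$ be the solution with drift
\[
b^\eps(u):=-c\max(u,\eps)^{-3}\in\cB_c.
\]
Denote by $Q^\eps_t$, $\mu^\eps$ and $L_\eps$ the associated semigroup, invariant measure and Lipschitz constant. By comparison, $v^{\eps,x}$ decreases as $\eps\downarrow0$ to a nonnegative limit $u^x$, which is adapted to the noise.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Continuity.} Let $T\geq1$ and $s\leq1/2$. Let $h^{j,\eps}$ be the solution of the heat equation started at time $js$ from $v^{\eps,x}_{js}$, with boundary values $a,a'$. By \eqref{barv}, Lemma \ref{JN} and \eqref{cover},
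\[
\E\max_{j\leq T/s}\ \sup_{[js,(j+2)s]\times[0,1]}|v^{\eps,x}-h^{j,\eps}|^8\leq CTs^{1/2}.
\]
As $\eps\downarrow0$, the function $h^{j,\eps}$ decreases to a function $h^j$ which is continuous for $t>js$, and for $t\geq0$ if $j=0$. By Fatou's lemma, the same bound holds for $u^x-h^j$. Letting $s\to0$, we see that almost surely the oscillation of $u^x$ vanishes at every point. Thus $u^x$ is continuous. By Dini's theorem, $v^{\eps,x}\to u^x$ locally uniformly.

\emph{Maximality.} On a compact subset of $\{u^x>0\}$, the reflection measure of $v^{\eps,x}$ vanishes, and $b^\eps(v^{\eps,x})\to-c(u^x)^{-3}$ uniformly. So $u^x$ is a local solution. Let $u$ be another local solution started from $x$. Since $-cu^{-3}\leq b^\eps(u)$, we have
\[
\cH(u-v^{\eps,x})\leq L_\eps(u-v^{\eps,x})\qquad\text{on }\{u>v^{\eps,x}\}.
\]
Hence $u\leq v^{\eps,x}$ for all $\eps$, and $u\leq u^x$.

\emph{The semigroup.} Let $Q_t(x,\cdot)$ be the law of $u^x_t$. The bounds \eqref{tv} and \eqref{mean} hold for $v^{\eps,x}$ uniformly in $\eps$, and they pass to the limit by lower semicontinuity. This proves (ii).

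For $f$ bounded and continuous on $K$, the functions $Q^\eps_tf$ are equicontinuous for $\|\cdot\|_1$ and converge pointwise to $Q_tf$. We may therefore pass to the limit in the Markov property of $v^{\eps,x}$. By Lemma \ref{static}, we also have
\begin{equation}\label{twotime}
\int f\,Q^\eps_tg\d\mu^\eps\longrightarrow\int f\,Q_tg\d P^\delta_{a,a'}
\end{equation}
for all bounded $L^2$-continuous $f$ and $g$. Hence $Q_t$ is symmetric with respect to $P^\delta_{a,a'}$, which is then invariant.

If $u$ is a local solution with law $P^\delta_{a,a'}$ at all times, then $u_t\leq u^{u_0}_t$, and both sides have the same law. They are thus almost surely equal, simultaneously for all $t$ by continuity. This completes the proof of (i).

\emph{Ergodicity.} If $P^\delta_{a,a'}(A)=0$, then $Q_t\mathbf 1_A$ vanishes almost everywhere by invariance. It is continuous, so it vanishes everywhere.

Next, let $X$ have law $P^3_{a,a'}$ and be independent of the noise. By comparison, $u^x_t\leq\bar v^x_t\leq G_tx+\bar v^X_t$. Hence $V:=\|\cdot\|_1$ satisfies
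\[
Q_tV\leq Ce^{-\pi^2t/2}V+\E\|X\|_1.
\]
By \eqref{tv}, for every $R$ there is $t$ such that $\|Q_t(x,\cdot)-Q_t(y,\cdot)\|_\TV\leq1$ whenever $V(x),V(y)\leq R$. In other words, $V$ is a Lyapunov function whose sublevel sets are small. Harris' theorem, in the form of \cite[Theorem 1.5]{HMS}, gives the exponential bound in (iii).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{unif}]
Let $\eps,\alpha>0$, and set $\beta_n:=\sup_{u\geq\alpha}|b_n(u)+cu^{-3}|$. The assumptions imply that $\beta_n\to0$. On the set $\{v^{n,x}>v^{\eps,x}+\alpha\}$ we have
\[
\cH(v^{n,x}-v^{\eps,x})\leq L_\eps(v^{n,x}-v^{\eps,x})+\beta_n.
\]
Hence $v^{n,x}_t-v^{\eps,x}_t\leq e^{L_\eps t}(\alpha+\beta_nt)$. Letting $n\to\infty$, then $\alpha\to0$, then $\eps\to0$, we find that $\|(v^{n,x}_t-u^x_t)_+\|_\infty\to0$ almost surely.

Let $f:=\arctan\|\cdot\|_1$ and $F_n:=Q_tf-Q^{b_n}_tf$. These functions are equicontinuous, and $\liminf F_n\geq0$. Moreover,
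\[
\int F_n\d\mu^{b_n}=\int(Q_tf-f)\d\mu^{b_n}\longrightarrow0
\]
by Lemma \ref{static} and invariance. Lemma \ref{ascoli} gives $F_n(x)\to0$. Together with the one-sided bound above, this shows that $\|v^{n,x}_t\|_1\to\|u^x_t\|_1$ in probability, and then that $\|v^{n,x}_t-u^x_t\|_1\to0$ in probability.
\end{proof}

\begin{rk}
Since $\Lambda$ is arbitrary in Proposition \ref{close}, we also obtain
\[
\sup_{a,a',x}\ \E\sup_{t\leq1}\|u^x_t-\bar v^x_t\|_\infty\longrightarrow0\qquad\text{as }\delta\uparrow3.
\]
So the Bessel SPDE converges to the Nualart--Pardoux equation from below, uniformly in the data.
\end{rk}

\subsection{The Dirichlet form and the renormalised drift}\label{sec_form}

Let $u$ be the stationary solution. The Dirichlet form of $(Q_t)$ on $L^2(P^\delta_{a,a'})$ is
\[
\mathcal E(F):=\lim_{t\to0}\frac1{2t}\E\big(F(u_t)-F(u_0)\big)^2.
\]

\begin{prop}
If $F\in C^1(L^2(0,1))$ has a bounded gradient, then
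\[
\mathcal E(F)=\frac12\int\|\nabla F\|^2_{L^2}\d P^\delta_{a,a'}.
\]
\end{prop}

\begin{proof}
The inequality $\leq$ follows from \eqref{energy}, \eqref{twotime} and Fatou's lemma.

For the converse, suppose first that $F$ is a function of finitely many coordinates $\langle h_i,\cdot\rangle$, with $h_i\in C^2_c(0,1)$. Almost surely $u_0>0$ on $(0,1)$, so the equation holds on the support of $h_i$ for a positive time. Thus $\langle h_i,u_t-u_0\rangle=\int_0^t\!\int h_i\d\xi+O(t)$ almost surely as $t\to0$. It follows that $t^{-1/2}(F(u_t)-F(u_0))$ converges in law to $\|\nabla F(u_0)\|_{L^2}\,\mathcal N$, where $\mathcal N$ is an independent standard Gaussian variable. Fatou's lemma gives the inequality $\geq$.

For general $F$, let $\Pi_n$ be orthogonal projections onto finite-dimensional subspaces of $C^2_c(0,1)$ which increase to the identity. The inequality $\leq$ and dominated convergence give $\mathcal E(F-F\circ\Pi_n)\to0$, and the claim follows.
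\end{proof}

Let $h\in C^2_c(0,1)$, and let $\Phi(X):=\exp(-\int\vartheta X^2)$ with $\vartheta\geq0$ bounded. By polarisation,
\[
\frac1t\,\E[\Phi(u_0)\langle h,u_t-u_0\rangle]\longrightarrow-\frac12\,\E[\partial_h\Phi(u_0)]\qquad\text{as }t\to0.
\]
By the integration by parts formula of \cite[Theorem 3.1]{EA}, this limit equals
\[
\frac12\,\E[\langle h'',u_0\rangle\Phi(u_0)]+\frac{\kappa(\delta)}2\int_0^1h_r\int_0^\infty\big(\Sigma_r(\Phi\,|\,z)-\Sigma_r(\Phi\,|\,0)\big)z^{\delta-4}\d z\d r.
\]
Here $\Sigma_r(\Phi\,|\,z)\,z^{\delta-1}\d z=\E[\Phi(u_0);\,u_0(r)\in\mathrm dz]$. This is the drift of \eqref{renorm}, tested against $\Phi$. We do not study the local times $\ell^z_{t,r}$ themselves.

\subsection{Smaller dimensions?}

Theorem \ref{main} shows that the loss of monotonicity of the drift at $\delta=3$ is not a threshold for the strong Feller property. It does not settle the question for all $\delta>0$. The value of $\delta_\gamma$ comes from the compactness argument of Lemma \ref{bounded}, and we have no numerical bound on it. The smallness of $3-\delta$ is needed because Lemma \ref{contraction} borrows its contraction from the Nualart--Pardoux equation. For $\delta=1$ or $\delta=2$, one would have to show by other means that a perturbation of scale $\sigma$ has an effect $O(\sigma^\beta)$ for some $\beta>2$, uniformly in the initial condition. We do not know whether this is true.

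\appendix

\section{Proof of a technical lemma from Section \ref{sec_prelim}}\label{app}

\begin{proof}[Proof of Lemma \ref{static}]
By scaling we may take $I=[0,1]$. We show the boundary values as subscripts, and write $\preceq$ for the stochastic order.

\emph{Step 1: positive boundary values.} For $a,a'>0$ and $\delta'\in[2,3]$, the absolute continuity relations between Bessel processes \cite[Chapter XI]{RY} give
\begin{equation}\label{ac}
P^{\delta'}_{a,a'}(\mathrm dX)=\frac{I_{1/2}(aa')}{I_{\delta'/2-1}(aa')}\exp\Big(-\frac{\kappa(\delta')}2\int_0^1\frac{\mathrm dr}{X_r^2}\Big)P^3_{a,a'}(\mathrm dX),
\end{equation}
where $I_\nu$ is the modified Bessel function. Let $(a_n,a_n')\to(a,a')\in(0,\infty)^2$. The weights $\exp(2\int B_n(X))$ converge to $\exp(-\frac12\kappa(\delta)\int X^{-2})$ along every sequence of paths which converges uniformly to a positive path. They are dominated by $W:=\exp(c_0\int X^{-2})$.

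Since $c_0<1/8$, formula \eqref{ac} shows that some power $W^q$, with $q>1$, has bounded expectation under $P^3_{a_n,a_n'}$. Bessel bridges are weakly continuous in their endpoints \cite[Chapter XI]{RY}. We conclude that $\mu^{b_n}_{a_n,a_n'}\to P^\delta_{a,a'}$ weakly on $C([0,1])$.

\emph{Step 2: stochastic order.} Let $b\in\cB_{c_0}$ and let $f$ be bounded and Borel. By \eqref{apriori}, the functions $Q^b_tf$, $t\geq1$, are equi-Lipschitz. The measure $\mu^b$ has full support in the connected set $K$, so it is ergodic. The Ces\`aro means of $Q^b_tf(x)$ therefore converge to $\mu^b(f)$ for every $x\in K$. By comparison, $\mu^b$ is stochastically increasing in $b$.

For small $\eps$ we have $-c_0\max(u,\eps)^{-3}\leq b(u)\leq0$. Define $\delta'\in(2,3)$ by $c(\delta')=c_0$. Letting $\eps\to0$ and using Step 1, we get
\begin{equation}\label{order}
P^{\delta'}_{a,a'}\preceq\mu^b_{a,a'}\preceq P^3_{a,a'}
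\end{equation}
for $a,a'>0$. All three measures are weakly continuous in $(a,a')$, the middle one because its weight is bounded and continuous. So \eqref{order} holds for all $a,a'\geq0$.

\emph{Step 3: general boundary values.} Let $s\in(0,1/2)$. Under $\mu^{b_n}_{a,a'}$, given $(X_s,X_{1-s})$, the path on $[s,1-s]$ has the law $\mu^{b_n}$ of the corresponding domain. By \eqref{order}, the laws of $(X_s,X_{1-s})$ are tight in $(0,\infty)^2$. Any subsequence has a further subsequence along which they converge to a limit $m_s$, for every rational $s$. By Step 1, the law of the path on $[s,1-s]$ then converges to the mixture, according to $m_s$, of $\delta$-dimensional Bessel bridges over $[s,1-s]$.

By \eqref{order} again, $m_s$ converges to the Dirac mass at $(a,a')$ as $s\to0$. Moreover, the $L^2$ norm of the path outside $[s,1-s]$ tends to $0$ in probability, uniformly in $n$. Bessel bridges are weakly continuous in their endpoints and, by scaling, in their length. Hence $\mu^{b_n}_{a,a'}\to P^\delta_{a,a'}$ weakly in $L^2$ along the subsequence, and therefore along the whole sequence.
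\end{proof}

\end{document}
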